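\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sig}{sig}
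\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Systolic geometry of quantum noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Polterovich showed that localizing a quantum system in phase space by a Berezin-Toeplitz measurement produces noise, with a bound that deteriorates as the cover becomes irregular. We prove a noise-localization uncertainty relation which holds for every quantum measurement and whose constant depends only on the dimension. For a cover of a $2n$-dimensional phase space by sets of volume at most $V$ and of diameter below a fixed threshold, the noise is at least $c_n\hbar V^{-1/n}$ in the classical limit. A second version, in terms of diameters, holds uniformly down to the Planck scale. On the classical side, we prove the Poisson bracket conjecture for covers of symplectically aspherical manifolds by symplectic balls, in all dimensions. In place of Floer theory we use minimal separating hypersurfaces and a new systolic inequality for almost commuting matrices.
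\end{abstract}

\tableofcontents

\section{Introduction}

A measurement which finds the position of a quantum system in its phase space is necessarily noisy. Using Floer theory, Polterovich \cite{P1,P2} turned this principle into an inequality: the noise times the size of the cells is at least a constant times $\hbar$. His inequality comes with three restrictions. The measurement has to be the quantization of a smooth partition of unity. The constant decays with the combinatorial complexity of the cover. Finally, the cover is fixed before $\hbar\to0$. The last two restrictions are the subject of Questions 8.1 and 8.2 of \cite{P2}, and Question 8.1 has become known as the Poisson bracket conjecture.

In this paper we find a different source of quantum noise, which belongs to systolic geometry and index theory. It applies to all measurements, and it does not depend on how many sets of the cover overlap.

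\subsection{Registration by an arbitrary measurement}

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold. A {\it cover} means a finite cover $\cU=\{U_1,\dots,U_L\}$ by non-empty open sets. We measure its size by
$$\cV(\cU)=\max_i\Big(\int_{U_i}\omega^n\Big)^{1/n}.$$
If the $U_i$ are symplectic balls, this is the largest of their capacities $\pi r_i^2$.

In all quantum statements $[\omega]/2\pi$ is integral, and $T_m$ is the standard Berezin-Toeplitz quantization associated with a compatible almost complex structure (see Section \ref{subsec-quant}). It acts on Hilbert spaces $H_m$, and $\hbar=1/m$. We write $G_m(X)=T_m(1_X)$. Thus $X\mapsto\langle G_m(X)\xi,\xi\rangle$ is the phase space distribution of a state $\xi$.

A measurement with outcomes in $\Omega_L=\{1,\dots,L\}$ is a {\it POVM}, that is, a collection $A=\{A_1,\dots,A_L\}$ of non-negative operators with sum $1$. For $I\subset\Omega_L$ put $A_I=\sum_{i\in I}A_i$ and $U_I=\bigcup_{i\in I}U_i$. We say that a POVM $A$ on $H_m$ {\it registers in $\cU$ with error $\eps$} if
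\begin{equation}\label{eq-register}
A_I\le G_m(U_I)+\eps\qquad\text{for all } I\subset\Omega_L .
\end{equation}
In words, the probability of an outcome in $I$ exceeds the phase space mass of $U_I$ by at most $\eps$, in every state. This is a calibration condition in the spirit of \cite{BP}. The POVMs $\{T_m(f_i)\}$ of \cite{P2}, where $\{f_i\}$ is a partition of unity subordinated to $\cU$, satisfy it with $\eps=0$. In general the operators $A_i$ need not have symbols, and they need not almost commute with quantized functions.

We denote by $\cN_{in}(A)\in[0,1]$ the {\it inherent noise} of $A$ introduced in \cite{P2}. Its definition is recalled in Section \ref{subsec-povm}.

\subsection{A universal noise-localization uncertainty relation}

Put $\eps_n=1/(100n)$. A cover is called {\it fine} if there is a smooth map $u:M\to S^{2n}\subset\R^{2n+1}$ of non-zero degree with $\diam u(U_i)<\eps_n$ for all $i$. This is a topological condition. It holds as soon as the diameters of the $U_i$ are below a threshold depending only on $M$ and a Riemannian metric. The sets may be disconnected, arbitrarily thin, and may overlap with arbitrary multiplicity. Our main result is the following.

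\begin{thm}\label{thm-main}
There is a constant $c_n>0$, depending only on $n$, with the following property. For every fine cover $\cU$ there exist $m_0$ and $\eps>0$ such that every POVM $A$ on $H_m$, $m\ge m_0$, which registers in $\cU$ with error $\eps$ satisfies
$$\cN_{in}(A)\cdot\cV(\cU)\ge c_n\hbar .$$
\end{thm}

Here $m_0$ and $\eps$ depend on the cover and on the quantization. If we measure the sets by their diameters, the dependence on the cover disappears as well. Fix a Riemannian metric on $M$.

\begin{thm}\label{thm-planck}
There exist $c,r_0,m_0>0$, depending only on the metric and the quantization, with the following property. Let $m\ge m_0$, let $\cU$ be any cover by sets of diameter at most $r\le r_0$, and let $A$ be any POVM on $H_m$ which registers in $\cU$ with error $\eps_n$. Then
$$\cN_{in}(A)\ge\frac{c\,\hbar}{r^2+\hbar}.$$
\end{thm}

For covers by metric balls this answers Question 8.2 of \cite{P2} affirmatively, for all measurements. Both theorems are sharp up to the constants. Fineness cannot be dropped: some of the regular covers treated in \cite{P2} admit a measurement with no noise at all (Section \ref{subsec-sharp}).

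\subsection{The Poisson bracket conjecture for balls}

Put $K_L=[-1,1]^L$. For a smooth partition of unity $f=\{f_i\}$ and $x\in K_L$ write $f_x=\sum x_if_i$. Following \cite{P2}, define
$$\nu_c(f)=\max_{x,y\in K_L}\max_M|\{f_x,f_y\}|,\qquad pb(\cU)=\inf_f\nu_c(f),$$
where $f$ runs over the partitions of unity subordinated to $\cU$. Question 8.1 of \cite{P2} asks whether $pb(\cU)\ge C(M,\omega)/\max_ie(U_i)$, where $e$ is the displacement energy.

The {\it multiplicity} of a cover is the largest number of its sets with a common point. We call $\cU$ {\it essential} if it has no open refinement of multiplicity at most $2n$.

\begin{thm}\label{thm-pb}
Every essential cover of a closed symplectic $2n$-manifold satisfies
$$pb(\cU)\cdot\cV(\cU)\ge\frac1{1000\,n^4}.$$
\end{thm}

Some topological assumption is needed here, since a cover by thin bands between level sets of a Morse function has $pb=0$. Recall that $M$ is {\it symplectically aspherical} if $\omega$ vanishes on $\pi_2(M)$.

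\begin{cor}\label{cor-balls}
Let $\cU$ be a cover of $M$ by symplectically embedded balls. Assume that $M$ is symplectically aspherical, or that $\cU$ is fine. Then
$$pb(\cU)\ge\frac{1}{1000\,n^4\,\max_ie(U_i)} .$$
\end{cor}

Thus on tori, for instance, the conjectured inequality holds for all covers by balls, however they are embedded and however they intersect. We make no claim about arbitrary displaceable sets, for which $\max_i e(U_i)$ can be much smaller than $\cV(\cU)$.

\medskip\noindent{\sc Comparison with earlier work:}
\begin{itemize}
\item On surfaces the Poisson bracket conjecture was proved by Buhovsky, Logunov and Tanny \cite{BLT}, and in positive genus also by Payette \cite{Pay}. In higher dimensions, the bounds of \cite{EPZ,P2} and their improvements by Seyfaddini \cite{S}, Ishikawa \cite{I}, Tanny \cite{T} and Buhovsky and Tanny \cite{BT} decay with the number of sets or with the degree of the cover. This is so even for covers by balls.
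\item The bounds on the noise in \cite{P1,P2} concern POVMs of the form $\{T_m(f_i)\}$. Charles and Polterovich \cite{CP} reached the scale $r\sim\sqrt\hbar$ for such POVMs, under bounds on three derivatives of the $f_i$. See \cite{BHL} for other noise inequalities, for joint measurements of position and momentum.
\item The proof of Theorem \ref{thm-pb} adapts the method of minimal separating hypersurfaces. Guth \cite{G1} brought this method, which goes back to Schoen and Yau, into systolic geometry. We follow Papasoglu's proof \cite{Pa} of Guth's theorem on volumes of balls \cite{G2}; see also \cite{N}. Our random partitions are those of Kleinberg and Tardos \cite{KT}. Averaging over the level sets of the $f_i$ is also central in \cite{BLT}.
\item The Bott index is a well known obstruction to approximating almost commuting matrices by commuting ones, and to the existence of localized bases; see Choi \cite{Ch} and Hastings and Loring \cite{HL}. For the Clifford spectrum see \cite{BD,Lo}. The main new ingredient of this paper is Theorem \ref{thm-matrix}, which makes this obstruction quantitative with a constant independent of the number of matrices.
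\end{itemize}

\noindent{\sc Organization of the paper:}
Section \ref{sec-prelim} contains preliminaries. Section \ref{sec-pb} proves Theorem \ref{thm-pb} and Corollary \ref{cor-balls}, and serves as a model for the quantum argument. In Section \ref{sec-bott} we attach an index to a registration. Section \ref{sec-matrix} proves the systolic inequality for POVMs. In Section \ref{sec-quantum} we deduce Theorems \ref{thm-main} and \ref{thm-planck} and discuss their sharpness. Section \ref{sec-further} lists two questions.

\section{Preliminaries}\label{sec-prelim}

From now on $d=2n$. We write $\|\cdot\|$ for the operator norm and for the uniform norm, and $\|\cdot\|_2$ for the Hilbert-Schmidt norm. For a Hermitian operator $Y$, let $\rk_tY$ be the number of its eigenvalues in $[t,\infty)$. If $Y$ is invertible, $\sig Y$ is the number of positive eigenvalues minus the number of negative ones. An operator on $H$ is tacitly extended to tensor products $H\otimes\C^N$.

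\subsection{Noise and non-commutativity}\label{subsec-povm}

For a POVM $A$ and $x\in K_L$ put $A(x)=\sum x_iA_i$. Consider all representations $A_i=\int g_i\,dB$, where $B$ is a POVM on an auxiliary space and $\{g_i\}$ is a measurable partition of unity on that space. By definition,
$$\cN_{in}(A)=\inf_{B,g}\max_{x\in K_L}\Big\|\int g_x^2\,dB-A(x)^2\Big\| .$$
Put $\nu_q(A)=\max_{x,y\in K_L}\|[A(x),A(y)]\|$. The unsharpness principle \cite[Theorem 2.4]{P2} states that
\begin{equation}\label{eq-unsharp}
\cN_{in}(A)\ge\tfrac12\nu_q(A).
\end{equation}
All our lower bounds will be proved for $\nu_q$.

\subsection{Quantization}\label{subsec-quant}

Fix a compatible almost complex structure and a prequantum line bundle. Let $D_m$ be the spin$^c$ Dirac operator on $(0,*)$-forms with values in the $m$-th power of this bundle. Let $\Pi_m$ be the orthogonal projector onto $H_m=\ker D_m$. For a bounded Borel function $f$, possibly matrix valued, put $T_m(f)=\Pi_mf\Pi_m$. In the K\"ahler case, for large $m$, this is the usual quantization by holomorphic sections. We use two facts, valid for large $m$.
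\begin{itemize}
\item[(Q1)] $H_m$ consists of even forms, and the non-zero eigenvalues of $D_m$ have absolute value at least $a\sqrt m$, for some $a>0$ \cite{MM}.
\item[(Q2)] $(2\pi\hbar)^n\tr T_m(f)=(1+O(\hbar))\int_Mf\,\omega^n/n!$, uniformly in $f\ge0$. This is the leading term of the Bergman kernel on the diagonal \cite{DLM}.
\end{itemize}
For smooth $g$ we have $\|[D_m,g]\|\le C\|dg\|$. Hence $\|(1-\Pi_m)g\Pi_m\|\le C\sqrt\hbar\,\|dg\|$ by (Q1), and
\begin{equation}\label{eq-mult}
\|T_m(fg)-T_m(f)T_m(g)\|\le C\hbar\,\|df\|\,\|dg\| .
\end{equation}

\begin{lemma}\label{lem-weyl}
For every open $U\subset M$ and every $t>0$,
$$\limsup_{m\to\infty}\,(2\pi\hbar)^n\rk_tG_m(U)\le\int_U\omega^n/n!\,.$$
\end{lemma}

\begin{proof}
Put $G=G_m(U)$. If $h$ is smooth and $0\le h\le1_U$, then $\tr G^2\ge\tr T_m(h)^2$. Letting $h$ increase to $1_U$, we get from (Q2) and \eqref{eq-mult} that $\hbar^n\tr(G-G^2)\to0$. Since $0\le G\le1$, we have $\rk_tG\le\tr G+t^{-1}\tr(G-G^2)$. Now apply (Q2).
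\end{proof}

\subsection{Essential covers}

The next two statements are standard; compare \cite{Gr,RO}.

\begin{lemma}\label{lem-nerve}
Let $Z$ be a compact metric space and $v:Z\to\R^{d+1}\setminus0$ a continuous map. Suppose that $Z$ has an open cover of multiplicity at most $d$ such that $|v(z)-v(z')|<|v(z)|$ whenever $z,z'$ lie in the same set of the cover. Then $v$ is null-homotopic.
\end{lemma}

\begin{proof}
Take a finite subcover $\{O_\alpha\}$, points $z_\alpha\in O_\alpha$ and a subordinated partition of unity $\{h_\alpha\}$. Map the nerve linearly to $\R^{d+1}$ by $\alpha\mapsto v(z_\alpha)$. The simplex spanned by the sets containing $z$ goes into the open ball of radius $|v(z)|$ around $v(z)$. Hence the image of the nerve avoids $0$, and $v$ is homotopic to $\sum h_\alpha v(z_\alpha)$. The latter map factors through the nerve, whose dimension is less than $d$.
\end{proof}

\begin{prop}\label{prop-essential}
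A fine cover is essential. If $M$ is symplectically aspherical, then every cover by simply connected sets is essential.
\end{prop}

\begin{proof}
The first claim follows from Lemma \ref{lem-nerve} with $v=u$. For the second, suppose that there is a refinement of multiplicity at most $d$. We may take it finite and with connected sets. Their lifts to the universal cover $\widetilde M$ are permuted freely by $\pi_1=\pi_1(M)$. The nerve $K$ of the lifted cover has dimension less than $d$, the group $\pi_1$ acts freely on it, and there is an equivariant map $\widetilde M\to K$. Therefore the classifying map $M\to B\pi_1$ factors through $K/\pi_1$ up to homotopy. Since $\omega$ vanishes on spheres, $[\omega]$ is pulled back from $B\pi_1$. So $[\omega]^n=0$, which is absurd.
\end{proof}

\subsection{Balls in the simplex}

Let $\Delta\subset\R^L$ be the simplex of probability vectors. All distances, diameters and balls $B(p,r)$ in $\R^L$ refer to the $\ell^1$-norm, and balls are closed. The following observation is the reason why the multiplicity of a cover plays no role below.

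\begin{lemma}\label{lem-ball}
Let $\mu$ be a measure on $\Delta$ with $\mu\{q:q_i>0\}\le b$ for all $i$. Then $\mu(B(p,1))\le2b$ for every $p\in\Delta$.
\end{lemma}

\begin{proof}
For $q\in\Delta\cap B(p,1)$ we have $\sum_i(p_i-q_i)_+\le\frac12$. Hence $\sum_ip_i1_{\{q_i>0\}}\ge\frac12$. Integrate this inequality in $q$.
\end{proof}

\section{Poisson bracket invariants of essential covers}\label{sec-pb}

Fix a partition of unity $f$ subordinated to $\cU$, and a number $\nu>\nu_c(f)$.

\subsection{An adapted metric}

\begin{lemma}\label{lem-metric}
There is a smooth Riemannian metric on $M$ such that $|df_x|\le1$ for all $x\in K_L$, and whose volume form is at most $(2d^2\nu)^n\omega^n/n!$.
\end{lemma}

\begin{proof}
Fix $z\in M$. Let $Z\subset T_z^*M$ be a compact neighborhood of $\{d_zf_x:x\in K_L\}$ such that the Poisson pairing is less than $\nu$ in absolute value on $Z\times Z$. Choose $\alpha_1,\dots,\alpha_d\in Z$ maximizing $|\alpha_1\wedge\dots\wedge\alpha_d|$. By Cramer's rule, in this basis every element of $Z$ has coordinates in $[-1,1]$. For the scalar product $2d\sum\alpha_j^2$ on $T_zM$ we thus have $|d_zf_x|^2\le\frac12$. The ratio of $\alpha_1\wedge\dots\wedge\alpha_d$ to $\omega^n/n!$ is, up to sign, the Pfaffian of the matrix of Poisson pairings of the $\alpha_j$. Its absolute value is less than $(d-1)!!\,\nu^n\le(d\nu)^n$.

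So both required inequalities hold strictly at $z$, and hence hold near $z$ for a local extension of the scalar product. Both are convex conditions on the dual metric, the second one by concavity of $\log\det$. We can therefore patch the dual metrics by a partition of unity.
\end{proof}

We use this metric in the rest of the section. The map $f:M\to\Delta$ is $1$-Lipschitz. Summing over an orthonormal frame, we also get $\sum_i|df_i|\le d$. Let $\cH^s$ be the Hausdorff measure defined by the sums $\sum\diam^s$, without a normalizing factor. Then $\cH^0$ counts points, and $\cH^d$ is $4^nn!\,\pi^{-n}$ times the Riemannian volume. Applying Lemma \ref{lem-ball} to the push-forward of $\omega^n$ by $f$, we find that
\begin{equation}\label{eq-b0}
\cH^d(B(z,1))\le b_0:=2\big(8d^2\nu\,\cV(\cU)/\pi\big)^n\qquad\text{for all }z\in M.
\end{equation}

We need Eilenberg's inequality \cite[2.10.25--26]{F}. If $Y\subset M$ is a Borel set with $\cH^s(Y)<\infty$, $s\ge1$, and $h$ is a Lipschitz function, then
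\begin{equation}\label{eq-eilenberg}
\int_\R\cH^{s-1}(Y\cap\{h=t\})\,dt\le\mathrm{Lip}(h|_Y)\,\cH^s(Y),
\end{equation}
and the integrand is measurable. For smooth $h$ the right hand side can be replaced by $\int_Y|dh|\,d\cH^s$, as one sees by cutting $Y$ into small pieces.

\subsection{Walls}

A closed set $W\subset M$ is called a {\it wall} if every connected component of $M\setminus W$ lies in one of the $U_i$.

\begin{lemma}\label{lem-wall}
For every compact $Y\subset M$ with $\cH^s(Y)<\infty$, $s\ge1$, there is a wall $W$ with $\cH^{s-1}(W\cap Y)\le d\cdot\cH^s(Y)$.
\end{lemma}

\begin{proof}
Choose $(i_1,t_1),(i_2,t_2),\dots$ independently and uniformly in $\Omega_L\times(0,1)$. Put $O_j=\{f_{i_j}>t_j\}$ and
$$W=\bigcup_j\Big(\{f_{i_j}=t_j\}\setminus(O_1\cup\dots\cup O_{j-1})\Big).$$
Almost surely every $i$ occurs with some $t<1/L$. Then finitely many $O_j$ cover $M$, and $W$ is closed. The first index $j$ with $z\in O_j$ is a locally constant function of $z\in M\setminus W$. Hence $W$ is a wall.

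A given point lies in $O_j$ with probability $\frac1L\sum_if_i=\frac1L$. So the expectation of $\cH^{s-1}(W\cap Y)$ is at most
$$\sum_{j\ge1}\Big(1-\frac1L\Big)^{j-1}\frac1L\sum_i\int_0^1\cH^{s-1}(Y\cap\{f_i=t\})\,dt\le\int_Y\sum_i|df_i|\,d\cH^s.$$
This is at most $d\cdot\cH^s(Y)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-pb} and Corollary \ref{cor-balls}}

Put $r_k=1-k/(d+1)$ and $b_k=(2d+2)^kb_0$. We construct walls $W_1,\dots,W_d$ such that $Y_k=W_1\cap\dots\cap W_k$ satisfies
\begin{equation}\label{eq-descent}
\cH^{d-k}(Y_k\cap B(z,r_k))\le b_k\qquad\text{for all }z\in M.
\end{equation}
For $Y_0=M$ this is \eqref{eq-b0}. Suppose that it holds for $k-1$. Define the cost of a set $W$ as $\cH^{d-k}(W\cap Y_{k-1})$. By Lemma \ref{lem-wall} there are walls of finite cost. Let $W_k$ be a wall whose cost is within $b_{k-1}$ of the infimum.

Fix $z$, and let $h$ be the distance from $z$. By \eqref{eq-eilenberg}, for some $r\in(r_k,r_{k-1})$ the sphere $\{h=r\}$ costs at most $(d+1)b_{k-1}$. By Lemma \ref{lem-wall} there is a wall $W$ such that $W\cap B(z,r_{k-1})$ costs at most $d\,b_{k-1}$. The set
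$$\big(W_k\cap\{h\ge r\}\big)\cup\{h=r\}\cup\big(W\cap\{h\le r\}\big)$$
is again a wall. Comparing it with $W_k$, we see that $W_k\cap\{h<r\}$ costs at most $(2d+2)b_{k-1}$. This proves \eqref{eq-descent}.

If $b_d<1$, then $Y_d$ is empty. The components of the $d$ sets $M\setminus W_k$ then form a refinement of $\cU$ of multiplicity at most $d$. For an essential cover we conclude that $b_d\ge1$, and so
$$\nu\,\cV(\cU)\ge\frac{\pi}{16d^2(2d+2)^2}\ge\frac{\pi}{2304\,n^4}>\frac1{1000\,n^4}.$$
This proves Theorem \ref{thm-pb}.

In Corollary \ref{cor-balls} the cover is essential by Proposition \ref{prop-essential}. The capacity of a ball in a closed symplectic manifold does not exceed its displacement energy \cite{U}. Hence $\cV(\cU)\le\max_ie(U_i)$, and the corollary follows. \qed

\begin{rem}
On any closed surface, a cover by displaceable discs is essential. Indeed, a partition of unity subordinated to a cover of multiplicity $2$ is Poisson commutative, and this is excluded by \cite{EPZ}. So for $n=1$ Theorem \ref{thm-pb} recovers, up to the constant, the bound on $pb$ for such covers obtained in \cite{BLT,Pay}.
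\end{rem}

\section{The Bott index of a registration}\label{sec-bott}

By {\it Clifford generators} we mean pairwise anticommuting Hermitian matrices $\gamma_j$ with $\gamma_j^2=1$. For Hermitian operators $Z_j$,
\begin{equation}\label{eq-clifford}
\Big(\sum_jZ_j\otimes\gamma_j\Big)^2=\sum_jZ_j^2+\sum_{j<k}[Z_j,Z_k]\otimes\gamma_j\gamma_k .
\end{equation}
We call the last sum the {\it commutator term}. If $\psi$ is a unit vector in the kernel of $\sum Z_j\otimes\gamma_j$, then $\sum|Z_j\psi|^2$ is at most the norm of the commutator term.

Fix Clifford generators $\sigma_0,\dots,\sigma_d$ on $\C^{2^n}$, and put $\sigma(v)=\sum v_j\sigma_j$ for $v\in\R^{d+1}$. Given a POVM $A$ and unit vectors $v_i=(v_{i0},\dots,v_{id})$, $i\in\Omega_L$, define
\begin{equation}\label{eq-S}
V_j=\sum_iv_{ij}A_i,\qquad S=\sum_{j=0}^dV_j\otimes\sigma_j .
\end{equation}
Note that $\|[V_j,V_k]\|\le\nu_q(A)$. We say that $A$ {\it has non-zero Bott index} with respect to $\{v_i\}$ if $S$ has no eigenvalues in $[-\frac34,\frac34]$ and $\sig S\ne0$.

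\subsection{Computing the index}

\begin{prop}\label{prop-index}
There is $c_0>0$, depending only on the quantization, such that the following holds for all large $m$. Let $u:M\to S^d$ be a smooth map of non-zero degree with $\sqrt\hbar\,\|du\|\le c_0$. Let $\cU$ be a cover with $\diam u(U_i)\le\eps_n$, and choose $v_i\in u(U_i)$. If $A$ registers in $\cU$ with error $\eps_n$, then
\begin{equation}\label{eq-close}
\|V_j-T_m(u_j)\|\le3\eps_n\qquad(j=0,\dots,d),
\end{equation}
and $A$ has non-zero Bott index with respect to $\{v_i\}$.
\end{prop}

\begin{proof}
\step1 Put $I(t)=\{i:v_{ij}>t\}$. Then $U_{I(t)}\subset\{u_j>t-\eps_n\}$, and \eqref{eq-register} gives
$$V_j+1=\int_{-1}^1A_{I(t)}\,dt\le\int_{-1}^1G_m(\{u_j>t-\eps_n\})\,dt+2\eps_n\le T_m(u_j)+1+3\eps_n .$$
The same argument applies to $-u_j$. This proves \eqref{eq-close}.

Put $s=\sigma\circ u$, so that $s^2=1$. By \eqref{eq-close}, $\|S-T_m(s)\|\le3(d+1)\eps_n\le0.09$. If $c_0$ is small, then by \eqref{eq-mult} the eigenvalues of $T_m(s)$ have absolute value at least $0.9$. Hence $S$ has no eigenvalues in $[-\frac34,\frac34]$, and $\sig S=\sig T_m(s)$.

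\step2 Let $\cE_\pm$ be the eigenbundles of $s$. The operator $D'=\frac12(D_m+sD_ms)$ commutes with $s$. It is the direct sum of the operators $D_m$ twisted by $\cE_+$ and by $\cE_-$. Further, $\|D'-D_m\|\le Cc_0\sqrt m$. Let $\Pi'$ be the spectral projector of $D'$ for the interval $[-\frac a2\sqrt m,\frac a2\sqrt m]$. By (Q1) and the resolvent formula, $\|\Pi'-\Pi_m\|<0.1$ if $c_0$ is small.

Both projectors preserve the parity of forms, so the range of $\Pi'$ consists of even forms. Since $D'$ is odd, it vanishes on this range. Thus the range of $\Pi'$ is $\ker D'$, and this kernel is even. The operator $\Pi's\Pi'$ has spectrum in $\{0,\pm1\}$ and lies within $0.2$ of $\Pi_ms\Pi_m$. So the two have equally many positive eigenvalues and equally many negative ones. By the index theorem,
$$\sig T_m(s)=\int_M(\ch\cE_+-\ch\cE_-)\,e^{m\omega/2\pi}\,\mathrm{Td}(M)=\pm2\deg u .$$
The last equality holds because $\cE_\pm$ are the pull-backs of the half-spinor bundles of $S^d$, whose Chern characters differ by twice a generator of $H^d(S^d;\mathbb Z)$.
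\end{proof}

\subsection{Counting approximate eigenvalues}

For a Hermitian operator $Y$ let $E_\rho(Y,y)$ be its spectral projector for the interval $[y-\frac\rho2,y+\frac\rho2]$. Since $\int E_\rho(Y,y)\,dy=\rho$, for every operator $B$ we have
\begin{equation}\label{eq-coarea}
\int_\R\|E_\rho(Y,y)B\|_2^2\,dy=\rho\,\|B\|_2^2 .
\end{equation}
This identity will play the role of Eilenberg's inequality.

\begin{lemma}\label{lem-count}
Let $Y_1,\dots,Y_k$ be Hermitian operators and $P$ an orthogonal projector on a finite-dimensional space $H$. Let $\theta>0$ and $\rho=8k\theta$. Let $Z$ be the set of $y\in\R^k$ for which there is a unit vector $\psi\in H\otimes\C^N$ with
$$|(1-P)\psi|\le\tfrac14,\qquad|(Y_j-y_j)\psi|\le\theta\quad(j=1,\dots,k).$$
Then
\begin{itemize}
\item[(i)] $\|E_\rho(Y_k,y_k)\cdots E_\rho(Y_1,y_1)P\|_2^2\ge\frac14$ for all $y\in Z$, the norm being taken on $H$;
\item[(ii)] the Lebesgue measure of $Z$ is at most $4\rho^k\rank P$.
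\end{itemize}
\end{lemma}

\begin{proof}
Each $E_\rho(Y_j,y_j)$ moves $\psi$ by at most $2\theta/\rho=1/(4k)$. So the product in (i) moves $\psi$ by at most $\frac12$, and its operator norm is at least $\frac12$. This gives (i). To get (ii), integrate (i) over $y_k,\dots,y_1$ in this order and use \eqref{eq-coarea}.
\end{proof}

\section{A systolic inequality for POVMs}\label{sec-matrix}

This section is about matrices only. Its main result says that if a POVM has non-zero Bott index, then one of its elements has rank at least of the order of $\nu_q^{-n}$. The point is that the constant does not depend on the number $L$ of elements.

\begin{thm}\label{thm-matrix}
Put $\kappa=\frac1{21}\big(128d^2(4d+1)\big)^{-d}$. Let $A^{(m)}$ be a sequence of POVMs on a fixed set $\Omega_L$, acting on finite-dimensional spaces $H_m$. Assume that all of them have non-zero Bott index with respect to fixed unit vectors $v_1,\dots,v_L\in\R^{d+1}$. Let $\nu_m\ge\nu_q(A^{(m)})$ be positive numbers tending to $0$. Then for some $i$ and some $t>0$,
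$$\limsup_{m\to\infty}\nu_m^n\rk_tA^{(m)}_i>\kappa .$$
\end{thm}

In the rest of the section we assume, on the contrary, that
\begin{equation}\label{eq-contrary}
\limsup_{m\to\infty}\nu_m^n\rk_tA^{(m)}_i\le\kappa\qquad\text{for all }i\text{ and all }t>0 .
\end{equation}
We usually omit the index $m$. Adding a zero operator if necessary, we may assume that $L$ is even.

Here is the plan. The index is carried by a subset of $\R^L$, the Clifford spectrum. It depends on a Euclidean structure, which we are free to vary from point to point. We construct $d$ polyhedral walls as in Section \ref{sec-pb}, with Hilbert-Schmidt norms in place of areas. Along their intersection we use a Euclidean structure which sees almost nothing but the $d$ normal directions. This removes the dependence on $L$. The Clifford spectrum then misses the intersection, and so it cannot carry the index.

\subsection{The Clifford spectrum}

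Define $v:\R^L\to\R^{d+1}$ by $v(p)=\sum p_iv_i$. This map is $1$-Lipschitz from the $\ell^1$-norm to the Euclidean norm. It is onto: if a unit vector $w$ were orthogonal to all $v_i$, then $\sigma(w)$ would anticommute with $S$, and $\sig S$ would vanish. In particular $L\ge d+2$.

Let $\gamma_1,\dots,\gamma_L$ be Clifford generators on the spinor space $\bS=\bS^+\oplus\bS^-$ of $\R^L$. For a real $L\times L$ matrix $\Lambda$ and $p\in\R^L$ put
$$C_\Lambda(p)=\sum_{j,i}\Lambda_{ji}(A_i-p_i)\otimes\gamma_j .$$
Let $\cX$ be the finite set of $L\times L$ matrices whose first $d$ rows belong to $\{\pm1\}^L$ and whose other rows vanish.

\begin{lemma}\label{lem-aniso}
For every $X\in\cX$, with first rows $x^1,\dots,x^d$, there is a positive definite symmetric matrix $\Lambda_X$, independent of $m$, with the following property. For all $p$, every unit vector $\psi\in\ker C_{\Lambda_X}(p)$ satisfies
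$$|(A(x^k)-x^k\cdot p)\psi|\le d\sqrt\nu\qquad(k=1,\dots,d).$$
\end{lemma}

\begin{proof}
The commutator term of $C_\Lambda(p)$ does not depend on $p$. For $\Lambda=X$ its norm is at most $\binom d2\nu$. Multiplying $\Lambda$ on the left by an orthogonal matrix replaces the $\gamma_j$ by unitarily equivalent generators. So the same bound holds for $\Lambda=(X^TX)^{1/2}$. Put $\Lambda_X=(X^TX)^{1/2}+\beta$. Since $\|[A_i,A_l]\|\le\nu$, for a small $\beta=\beta(L)>0$ the commutator term has norm at most $d^2\nu$.

Let $\Gamma$ be the non-negative matrix with entries $\mathrm{Re}\langle(A_i-p_i)\psi,(A_l-p_l)\psi\rangle$. By \eqref{eq-clifford} and the inequality $X^TX\le\Lambda_X^2$,
$$\sum_k|(A(x^k)-x^k\cdot p)\psi|^2=\tr(X^TX\Gamma)\le\tr(\Lambda_X^2\Gamma)\le d^2\nu .\qedhere$$
\end{proof}

Let $\cP$ be the convex hull of the identity matrix and all the $\Lambda_X$. Choose a matrix $\Lambda_*$ with $\det\Lambda_*>0$ such that the first $d+1$ coordinates of $\Lambda_*p$ form $v(p)$. Let $\cP_*$ be the union of $\cP$ and a path of invertible matrices from the identity to $\Lambda_*$. The set $\cP_*$ is compact and consists of invertible matrices. Hence, by \eqref{eq-clifford}, there is a number $R$, independent of $m$, such that for $\Lambda\in\cP_*$ every unit vector $\psi\in\ker C_\Lambda(p)$ satisfies
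\begin{equation}\label{eq-quasimode}
|(A_i-p_i)\psi|\le R\sqrt\nu\qquad(i=1,\dots,L).
\end{equation}
Any unit vector $\psi\in H\otimes\bS$ satisfying \eqref{eq-quasimode} is called a {\it quasimode at $p$}. Let $\Sigma=\Sigma_m$ be the compact set of points which have a quasimode.

For a quasimode, $p_i=\langle A_i\psi,\psi\rangle+O(\sqrt\nu)$. So $\Sigma$ lies within $O(\sqrt\nu)$ of $\Delta$. Further, \eqref{eq-clifford} and the spectral gap of $S$ give
\begin{equation}\label{eq-gap}
\sum_jV_j^2\ge\tfrac9{16}-O(\nu).
\end{equation}
It follows that for large $m$
\begin{equation}\label{eq-vbig}
|v(p)|>\tfrac23\qquad\text{for all }p\in\Sigma .
\end{equation}
For a continuous map $\Lambda:\R^L\to\cP$ define the {\it Clifford spectrum}
$$\Sigma_\Lambda=\{p:\ C_{\Lambda(p)}(p)\text{ is not invertible}\}.$$
It is a compact subset of $\Sigma$.

\begin{prop}\label{prop-topology}
For all large $m$ and every continuous $\Lambda:\R^L\to\cP$, the set $\Sigma_\Lambda$ is non-empty and the map $v:\Sigma_\Lambda\to\R^{d+1}\setminus0$ is not null-homotopic.
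\end{prop}

\begin{proof}
\step1 Put $O=\{p:v(p)\ne0\}$. The operators $C_{\Lambda(p)}(p):H\otimes\bS^+\to H\otimes\bS^-$ are invertible outside the compact set $\Sigma_\Lambda\subset O$. They define a class $\xi\in K^0_c(O)$ in K-theory with compact supports. Let $\Theta\in H^d(O;\R)$ be the pull-back of the fundamental cohomology class of $S^d$ by $v/|v|$, and put
$$\iota=\int_O\ch\xi\cup\Theta .$$
If the proposition fails, then $\Theta$ vanishes on an open neighborhood $O'\subset O$ of $\Sigma_\Lambda$. Since $\xi$ comes from $K^0_c(O')$, we get $\iota=0$. We show instead that $\iota=\pm\frac12\sig S$.

\step2 Deform $\Lambda$ within $\cP_*$ to the constant map $\Lambda_*$. The non-invertibility locus stays in $\Sigma$, so $\xi$ does not change. Use the coordinates $\Lambda_*p=(w,q)\in\R^{d+1}\times\R^{L-d-1}$, in which $O=\{w\ne0\}$. The family now has the form $\sum Z_j\otimes\gamma_j$, where the $Z_j$ are the operators $V_j-w_j$ and $Y_l-q_l$, and the $Y_l$ are fixed linear combinations of the $A_i$.

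Replace $Y_l$ by $\tau Y_l$, and let $\tau$ go from $1$ to $0$. By \eqref{eq-clifford} and \eqref{eq-gap}, for large $m$ the non-invertibility locus stays in a bounded part of $\{|w|\ge\frac12\}$. Thus we may compute $\xi$ with $Y_l=0$.

\step3 The class $\Theta$ is Poincar\'e dual to the closed submanifold
$$\mathcal R=\{(w,q):w=(s,0,\dots,0),\ s>0\}\cong\R^{L-d}$$
of $O$. So $\iota=\pm\int_{\mathcal R}\ch\xi$. Let $\gamma_0',\dots,\gamma'_{L-d-1}$ be Clifford generators on the graded spinor space $\bS'$ of $\R^{L-d}$. We may identify $\bS$ with $\C^{2^n}\otimes\bS'$, so that the generators become $\sigma_j\otimes\gamma_0'$ and $1\otimes\gamma'_l$, $l\ge1$. On $\mathcal R$ our family reads
$$(S-s\sigma_0)\otimes\gamma_0'-\sum_{l\ge1}q_l\gamma'_l ,$$
and its square is $(S-s\sigma_0)^2+|q|^2$. Deform the path $s\mapsto S-s\sigma_0$ to a path of diagonal Hermitian matrices, keeping it invertible near both ends. The family then splits into summands $\lambda(s)\gamma_0'-\sum q_l\gamma_l'$ with real functions $\lambda$. Such a summand represents a fixed Bott generator of $K^0_c(\mathcal R)$ multiplied by $\frac12(\mathrm{sign}\,\lambda(0)-\mathrm{sign}\,\lambda(\infty))$. The path has signature $\sig S$ at $s=0$ and signature $0$ for large $s$. Therefore $\iota=\pm\frac12\sig S\ne0$.
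\end{proof}

\subsection{The limiting density of states}

Since $\dim H=\sum\tr A_i\le\sum_i\rk_{1/(2L)}A_i+\frac12\dim H$, assumption \eqref{eq-contrary} shows that $\nu^n\dim H$ is bounded.

Consider the $C^*$-algebra of bounded sequences of operators on $H_m$, modulo the sequences tending to zero in norm. In this algebra $A_1,\dots,A_L$ are commuting non-negative elements with sum $1$. For a continuous function $g$ on $\R^L$, let $\hat g$ be a sequence representing $g(A_1,\dots,A_L)$. Passing to a subsequence, we may assume that
$$\nu^n\tr\hat g\to\int g\,d\mu\qquad\text{for all }g,$$
where $\mu$ is a finite non-negative measure on $\Delta$. If $g=\phi(p_i)$, we can take $\hat g=\phi(A_i)$. Hence \eqref{eq-contrary} gives $\mu\{p_i>0\}\le\kappa$. By Lemma \ref{lem-ball},
\begin{equation}\label{eq-mu}
\mu(B(p,\tfrac12))\le2\kappa\qquad\text{for all }p\in\R^L .
\end{equation}

\begin{lemma}\label{lem-PF}
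For every compact $F\subset\R^L$ there are orthogonal projectors $P_F$ on $H_m$ such that $\limsup\nu^n\rank P_F\le2\mu(F)$ and, for large $m$, every quasimode $\psi$ at a point of $F$ satisfies $|(1-P_F)\psi|\le\frac14$.
\end{lemma}

\begin{proof}
For fixed $g$ we have $|(\hat g-g(p))\psi|\to0$, uniformly over all $p\in\Sigma$ and all quasimodes $\psi$ at $p$. This is clear for polynomials, and follows in general by approximation. Take $g\ge0$ equal to $1$ on $F$, and a representative $\hat g\ge0$. The spectral projector of $\hat g$ for $[\frac12,\infty)$ has rank at most $2\tr\hat g$, and it has the second required property for large $m$. Now let $g$ run through a sequence decreasing to $1_F$, sufficiently slowly as $m\to\infty$.
\end{proof}

\subsection{Walls in the simplex}

\begin{prop}\label{prop-walls}
For all large $m$ there are closed sets $W_1,\dots,W_d\subset\R^L$ with the following properties.
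\begin{itemize}
\item[(i)] Each $\Sigma\setminus W_k$ is a disjoint union of relatively open sets of diameter at most $\frac12$.
\item[(ii)] There is a locally constant map $X:\Sigma\cap W_1\cap\dots\cap W_d\to\cX$ such that $C_{\Lambda_{X(p)}}(p)$ is invertible for every $p$ in this set.
\end{itemize}
\end{prop}

\begin{proof}
\step1 We first fix some data which do not depend on $m$. Put
$$\delta=\frac1{16d+4},\qquad r_k=\big(4(d-k)+1\big)\delta,\qquad b_k=5\kappa\,(8d^2)^d\,(4/\delta)^k .$$
Then $r_0=\frac14$, $r_d=\delta$ and $b_d=\frac5{21}<\frac14$.

Choose a grid of closed cubes in $\R^L$ of diameter $\eta\le4^{-L-1}\delta$. Translate it so that the boundaries of the cubes have $\mu$-measure zero. Keep finitely many cubes, whose union $N$ is a neighborhood of $\Delta$. The letter $F$ always denotes one of these cubes. Let $N'$ be the union of their boundaries. Choose a finite set $\cC$ which is $\delta$-dense in the $1$-neighborhood of $N$. For large $m$ we have $\Sigma\subset N$.

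\step2 By a {\it hyperplane} we mean a pair $h=(x,y)\in\{\pm1\}^L\times\R$, and also the set $\{p:x\cdot p=y\}$. Put $\rho=8d^2\sqrt\nu$ and $E_h=E_\rho(A(x),y)$. For $0\le k\le d$ define the weights
$$w(F;h_1,\dots,h_k)=\rho^{d-k}\,\|E_{h_k}\cdots E_{h_1}P_F\|_2^2 .$$
By \eqref{eq-coarea}, for every $x$,
\begin{equation}\label{eq-weights}
\int_\R w\big(F;h_1,\dots,h_{k-1},(x,y)\big)\,dy=w(F;h_1,\dots,h_{k-1}).
\end{equation}

A {\it tile} is a pair $(F,h)$. The {\it support} of a finite set of tiles is the union of the sets $F\cap h$. A finite set of tiles with support $W$ is a {\it wall} if every connected component of $N\setminus W$ has diameter at most $\frac12$. Since $N$ is locally connected, these components are open in $N$. So the support of any wall has property (i).

Given walls $\cW_1,\dots,\cW_k$, put
$$\mu_k(F)=\sum w(F;h_1,\dots,h_k),$$
where the sum is over all $h_1,\dots,h_k$ with $(F,h_j)\in\cW_j$. We shall choose the walls one after another, by a random procedure, so that
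\begin{equation}\label{eq-induction}
\sum_{F\subset B(p,r_k)}\mu_k(F)\le b_k\qquad\text{for all }p\in\R^L .
\end{equation}
For $k=0$ we have $\mu_0(F)=(8d^2)^d\nu^n\rank P_F$. So \eqref{eq-induction} holds for large $m$ by \eqref{eq-mu}, Lemma \ref{lem-PF} and the equality $\mu(N')=0$. Note that only finitely many different sums occur.

\step3 Suppose that $\cW_1,\dots,\cW_{k-1}$ have been chosen. Define the {\it cost} of a tile $(F,h)$ as $\sum w(F;h_1,\dots,h_{k-1},h)$, summed over all $h_j$ with $(F,h_j)\in\cW_j$. The cost of a set of tiles is the sum of the costs of its elements.

For $c\in\cC$ consider the random polytope
$$Q_c=\big\{p:\ x\cdot(p-c)\le t+t_x\ \text{ for all }x\in\{\pm1\}^L\big\}.$$
Here $t$ is uniform in $[r_k+\delta,r_k+2\delta]$, the $t_x$ are uniform in $[0,\delta]$, and all of them are independent. Thus
$$B(c,r_k+\delta)\subset Q_c\subset B(c,r_k+3\delta).$$
Let $h_x=(x,\ x\cdot c+t+t_x)$ be the hyperplanes defining $Q_c$. Let $\cT_c$ be the set of tiles $(F,h_x)$ with $F\cap h_x\cap Q_c\ne\emptyset$. Its support contains $N\cap\partial Q_c$, and all its cubes lie in $B(c,r_{k-1})$.

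We claim that the expected cost of $\cT_c$ is at most $2b_{k-1}/\delta$. Fix a cube $F$ and a point $p_F\in F$, and put $a_x=x\cdot(p_F-c)-t_x$. Call $x$ {\it active} if $a_x\ge\max_{x'}a_{x'}-2\eta$. If $(F,h_x)\in\cT_c$, then $x$ is active. For $x\ne x'$, the probability that $|a_x-a_{x'}|\le2\eta$ is at most $4\eta/\delta$. So the expected number of active $x$ is at most $1+4^L\cdot4\eta/\delta\le2$. Being active does not depend on $t$. By \eqref{eq-weights}, the average over $t$ of the cost of $(F,h_x)$ is at most $\mu_{k-1}(F)/\delta$. Summing over $F\subset B(c,r_{k-1})$ and using \eqref{eq-induction}, we get the claim.

Hence the event that $\cT_c$ costs at most $4b_{k-1}/\delta=b_k$ has probability at least $\frac12$. We sample each $Q_c$ conditionally on this event, independently for different $c$.

\step4 Every point of $N$ lies in the interior of some $Q_c$, and $\diam Q_c\le\frac12$. So $\bigcup_c\cT_c$ is a wall. Let $\cW_k$ be a wall of least cost among its subsets, with ties broken by a fixed ordering.

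Fix $c$. Delete from $\cW_k$ all the tiles $(F,h)$ with $F\subset B(c,r_k+\delta)$, and then add $\cT_c$. The result is again a wall. Indeed, a component of the complement of its support either lies in $Q_c$, or misses $Q_c$ and therefore misses the support of $\cW_k$. By minimality, the deleted tiles cost no more than $\cT_c$. In other words,
$$\sum_{F\subset B(c,r_k+\delta)}\mu_k(F)\le b_k .$$
Every ball $B(p,r_k)$ which meets $N$ lies in one of the balls $B(c,r_k+\delta)$. This proves \eqref{eq-induction}.

Every cube lies in a ball of radius $r_d$. So for $k=d$ we obtain
\begin{equation}\label{eq-small}
w(F;h_1,\dots,h_d)<\tfrac14\qquad\text{whenever }(F,h_k)\in\cW_k\text{ for all }k.
\end{equation}

\step5 We claim that, with probability tending to $1$ as $m\to\infty$,
\begin{itemize}
\item[(a)] no point of $\Sigma$ lies on $d+1$ of the sampled hyperplanes;
\item[(b)] no point of $\Sigma\cap N'$ lies on $d$ of the sampled hyperplanes.
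\end{itemize}
Here the hyperplanes are labelled by the triples $(k,c,x)$, so their number does not depend on $m$. Given all the earlier choices, the $2^L$ offsets $x\cdot c+t+t_x$ of one polytope have joint density at most $2\delta^{-2^L}$. Hence the joint law of all the offsets is supported in a fixed box, and its density is bounded independently of $m$. The same is then true for every subfamily of the offsets.

A quasimode at $p$ satisfies $|(A(x)-x\cdot p)\psi|\le LR\sqrt\nu$ for all $x\in\{\pm1\}^L$. Apply Lemma \ref{lem-count}(ii) with $\theta=LR\sqrt\nu$. For $d+1$ given labels, the offsets violating (a) form a set of measure $O(\nu^{n+1/2}\dim H)=O(\sqrt\nu)$. For $d$ given labels, the offsets violating (b) form a set of measure $O(\nu^n\rank P_{N'})$, which tends to $0$ since $\mu(N')=0$. The claim follows.

\step6 Fix an outcome satisfying (a) and (b), and let $W_k$ be the support of $\cW_k$. Take $p\in\Sigma\cap W_1\cap\dots\cap W_d$. By (a), for each $k$ the point $p$ lies on exactly one of the hyperplanes sampled at stage $k$, say $h_k=(x^k,y_k)$. By (b), it lies in exactly one cube $F$. Therefore $(F,h_k)\in\cW_k$ for all $k$. Let $X(p)\in\cX$ have first rows $x^1,\dots,x^d$. The map $X$ is locally constant, because the hyperplanes are closed and finite in number.

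Suppose that $\psi$ is a unit vector in the kernel of $C_{\Lambda_{X(p)}}(p)$. It is a quasimode at $p\in F$, so $|(1-P_F)\psi|\le\frac14$. By Lemma \ref{lem-aniso}, $|(A(x^k)-y_k)\psi|\le d\sqrt\nu$ for all $k$. Lemma \ref{lem-count}(i) with $\theta=d\sqrt\nu$ now gives $w(F;h_1,\dots,h_d)\ge\frac14$. This contradicts \eqref{eq-small}, and proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm-matrix}}

Fix a large $m$, and take $W_k$ and $X$ from Proposition \ref{prop-walls}. Since $\cP$ is compact and convex, the map $p\mapsto\Lambda_{X(p)}$ extends to a continuous map $\Lambda:\R^L\to\cP$. By (ii), $\Sigma_\Lambda$ misses $W_1\cap\dots\cap W_d$. So it is covered by the $d$ sets $\Sigma\setminus W_k$. By (i), $\Sigma_\Lambda$ has an open cover of multiplicity at most $d$ by sets of diameter at most $\frac12$. The map $v$ is $1$-Lipschitz and satisfies \eqref{eq-vbig}. By Lemma \ref{lem-nerve} it is null-homotopic on $\Sigma_\Lambda$. This contradicts Proposition \ref{prop-topology}, so \eqref{eq-contrary} is false. \qed

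\section{Applications to quantum measurements}\label{sec-quantum}

\subsection{Irregular covers: proof of Theorem \ref{thm-main}}

Put $c_n=\pi(n!\,\kappa)^{1/n}$. Suppose that the theorem fails for a fine cover $\cU$. By \eqref{eq-unsharp}, along a sequence $m\to\infty$ there are POVMs $A^{(m)}$ which register in $\cU$ with errors tending to $0$, and which satisfy
$$\nu_q(A^{(m)})\le\nu_m:=2c_n\hbar/\cV(\cU).$$
Let $u$ be the map from the definition of a fine cover, and fix $v_i\in u(U_i)$. By Proposition \ref{prop-index}, $A^{(m)}$ has non-zero Bott index for large $m$. Fix $i$ and $t>0$. For large $m$ we have $A_i^{(m)}\le G_m(U_i)+t/2$, and hence $\rk_tA_i^{(m)}\le\rk_{t/2}G_m(U_i)$. By Lemma \ref{lem-weyl},
$$\limsup\nu_m^n\rk_tA_i^{(m)}\le\Big(\frac{c_n}{\pi\cV(\cU)}\Big)^n\,\frac{\cV(\cU)^n}{n!}=\kappa .$$
This contradicts Theorem \ref{thm-matrix}. \qed

\subsection{The Planck scale: proof of Theorem \ref{thm-planck}}

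In this proof the constants $C$ depend only on the metric and the quantization. We may enlarge $r$ and assume that $r\ge\eps_n\sqrt\hbar/c_0$; this is at most $r_0$ if $m_0$ is large. Fix a smooth map $\R^d\to S^d$ of degree one which equals $(-1,0,\dots,0)$ outside the unit ball. Rescale it and transplant it to a fixed chart of $M$. If $r_0$ is small, we get a map $u:M\to S^d$ of degree $\pm1$ such that $\|du\|\le\eps_n/r$, and $u_0=-1$ outside a set of volume $Cr^{2n}$. Proposition \ref{prop-index} applies to $u$.

Take any $\nu>\nu_q(A)$ and put $\theta=(d+1)\sqrt\nu$. By \eqref{eq-unsharp}, it suffices to prove that $\nu\ge\hbar/(Cr^2)$. This is clear if $\theta>\frac1{20}$, so assume that $\theta\le\frac1{20}$.

Let $P$ be the spectral projector of the non-negative operator $T_m(1+u_0)$ for $[\frac12,\infty)$. By (Q2),
$$\rank P\le2\tr T_m(1+u_0)\le C(r^2/\hbar)^n .$$
Take $y\in\R^d$ with $|y|\le\frac12$. The operator $S-\sigma(s,y)$ has signature $\sig S\ne0$ for $s=0$, and signature $0$ for large $s$. So for some $s>0$ its kernel contains a unit vector $\psi$. By \eqref{eq-clifford},
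$$|(V_0-s)\psi|\le\theta,\qquad|(V_j-y_j)\psi|\le\theta\quad(j=1,\dots,d).$$
The first inequality and \eqref{eq-close} give $|(T_m(1+u_0)-1-s)\psi|\le0.08$. Hence $|(1-P)\psi|\le0.16$. Thus the set $Z$ of Lemma \ref{lem-count}, taken for $V_1,\dots,V_d$, contains the whole ball $\{|y|\le\frac12\}$. It follows that $1\le C\nu^n(r^2/\hbar)^n$, as required. \qed

\subsection{Sharpness}\label{subsec-sharp}

Let $\cU_r$ be a greedy cover by metric balls of small radius $r$ \cite[Example 3.1]{P2}. It carries a partition of unity with $\|df_x\|\le C/r$ for all $x\in K_L$ (see \cite{CP}). Taking $B=G_m$ in the definition of the inherent noise and using \eqref{eq-mult}, we get
$$\cN_{in}(\{T_m(f_i)\})\le\min(1,C\hbar/r^2).$$
Since $\cV(\cU_r)$ is comparable to $r^2$, Theorems \ref{thm-main} and \ref{thm-planck} are sharp up to the constants. The next two examples are direct consequences of theorems of Lin. They explain the roles of the volume and of fineness.

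\begin{exam}
Let $\phi$ be any volume-preserving homeomorphism of $M$ homotopic to the identity. Theorem \ref{thm-main} is equally sharp for the distorted cover $\phi^{-1}(\cU_r)$.

Indeed, consider two asymptotically multiplicative sequences of unital completely positive maps from $C(M)$ to the operators on $H_m$. Suppose that they eventually agree on every finite subset of total K-theory, and that their normalized traces converge to the same measure of full support. By \cite[Theorem 2.10]{L2} they are asymptotically unitarily equivalent. This applies to $T_m$ and $g\mapsto T_m(g\circ\phi)$. Hence a unitary conjugate of $\{T_m(f_i)\}$ registers in $\phi^{-1}(\cU_r)$ with error tending to $0$. Conjugation does not change the noise.
\end{exam}

\begin{exam}
Let $M=S^2\subset\R^3$, and let $\Phi=(q_1,q_2)$ be the projection to the equatorial plane. By \cite{L1}, a pair of Hermitian contractions with small commutator is close to a commuting Hermitian pair, uniformly in the dimension. So there are commuting pairs $Y=(Y_1,Y_2)$ with $\|Y_j-T_m(q_j)\|\to0$. Then $\|g(Y)-T_m(g\circ\Phi)\|\to0$ for every continuous $g$.

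Let $\cU$ be any cover by sets symmetric in the equator. Write $U_i=\Phi^{-1}(O_i)$ with open $O_i\subset\R^2$. Partition a neighborhood of the unit disc into Borel sets $B_i$ with compact closures in $O_i$. For large $m$ the projectors $A_i=1_{B_i}(Y)$ form a POVM, and $\cN_{in}(A)=0$. For each $I$ there is a continuous $g$ with $\sum_{i\in I}1_{B_i}\le g\le\max_{i\in I}1_{O_i}$. Hence $A$ registers in $\cU$ with error tending to $0$.

For instance, let each $U_i$ be the union of a disc of $\cU_r$ and its mirror image. This cover is essential, and it is regular in the sense of \cite{P2}. For large $m$, the quantization of any smooth subordinated partition of unity has noise at least of order $\hbar/r^2$. Yet a noiseless registration exists. So in Theorem \ref{thm-main} the word ``fine'' cannot be replaced by ``essential'' or by ``regular''.
\end{exam}

\section{Further directions}\label{sec-further}

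In the last example the natural map from $M$ to the nerve of the cover is null-homotopic. For a fine cover it is non-zero on the fundamental class.

\begin{question}
Does Theorem \ref{thm-main} hold for every cover whose nerve map is non-zero on $H_{2n}(M;\R)$?
\end{question}

Our proofs give constants of order $n^{-5}$ in Theorem \ref{thm-main} and $n^{-4}$ in Theorem \ref{thm-pb}.

\begin{question}
How do the optimal constants depend on $n$? Can a general measurement achieve a smaller constant than all Berezin-Toeplitz measurements?
\end{question}

\end{document}
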